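\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\eps}{\varepsilon}

\title{\Large\bf Approximating the Bandwidth of a Graph within $\log^{3/2+o(1)}n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that approximates the bandwidth of an
$n$-vertex graph within a factor $O(\log^{3/2}n\,(\log\log n)^{5/2})$.
The previous ratio was $O(\log^3 n\,(\log\log n)^{1/4})$ for general graphs and
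$O(\log^{5/2}n)$ for trees.

The algorithm rounds the standard semidefinite relaxation one scale at a time. At each scale
it adds Gaussian projections that keep the vertices evenly spread on the line. It stops their
slopes from accumulating by repeatedly passing to a Lipschitz approximation in a priced
shortest-path metric, an idea that Kolmogorov and Spalding-Jamieson used for balanced
separators.

We also determine the largest possible ratio between bandwidth and local density, up to
powers of $\log\log n$. It is $\log^{2+o(1)}n$. The previous bounds were $\Omega(\log n)$
and $O(\log^{7/2}n)$.
\end{abstract}

\section{Introduction}

Ordering the vertices of a graph so that all edges are short is one of the oldest layout
problems. It arises when one permutes a sparse symmetric matrix to bring its nonzero entries
close to the diagonal. For a graph $G=(V,E)$ with $n$ vertices and at least one edge, the
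\textbf{bandwidth} is
\[
 \bw(G)=\min_{\pi}\ \max_{xy\in E}|\pi(x)-\pi(y)|,
\]
where $\pi$ ranges over the bijections $V\to\{1,\dots,n\}$.

Computing the bandwidth is NP-hard~\cite{Pap}, and so is approximating it within any
constant, even on caterpillars~\cite{DFU}. Polylogarithmic approximations have been known
since the work of Feige~\cite{Feige}, but the exponent of the logarithm has stood at $3$
since 2001~\cite{DV,Lee}. Related problems have much smaller ratios. For example,
$O(\sqrt{\log n}\log\log n)$ is achievable for minimum linear arrangement~\cite{CHKR,FL}, and
$O(\log n)$ for cutwidth~\cite{Anand}. Our main result halves the exponent for bandwidth.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given an $n$-vertex graph $G$, finds
with high probability an ordering of bandwidth
$O(\bw(G)\cdot\log^{3/2}n\,(\log\log n)^{5/2})$.
\end{theorem}

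We do not know whether the exponent $3/2$ is optimal, even for the relaxation that we use.

\subsection{Local density}

\begin{definition}
The \textbf{local density} of $G$ is $D(G)=\max_{x\in V,\,r\ge1}(|B_G(x,r)|-1)/(2r)$, where
$B_G(x,r)$ is the set of vertices at graph distance at most $r$ from $x$.
\end{definition}

Clearly $D(G)\le\bw(G)$. How far apart the two can be is a long-standing question.
Bounded-degree expanders have ratio $\Omega(\log n)$, and the ratio is unbounded even for
trees~\cite{Chv,CS}. Feige~\cite{Feige} proved a polylogarithmic upper bound, which
Krauthgamer, Lee, Mendel and Naor~\cite{KLMN} sharpened to $O(\log^{7/2}n)$. To our
knowledge these were the best bounds. We show that the correct exponent is $2$.

\begin{theorem}\label{thm:density}
The maximum of $\bw(G)/D(G)$ over $n$-vertex graphs is at least
$\Omega(\log^2n/\log\log n)$ and at most $\log^2n\,(\log\log n)^{O(1)}$.
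\end{theorem}

In particular, the bound $\bw(G)=O(D(G)\log n)$ is false, and
Theorem~\ref{thm:main} cannot be proved by comparison with the local density.

\subsection{History}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|c|c|}
\hline
\textbf{Ratio} & \textbf{Graphs} & \textbf{Compared with} & \textbf{Year} & \textbf{Ref}\\
\hline
$O(\sqrt{n/\bw(G)}\,\log n)$ & all & SDP & 2000 & \cite{BKRV}\\
$O(\log^{7/2}n\,(\log\log n)^{1/2})$ & all & local density & 2000 & \cite{Feige}\\
$O(\log^{5/2}n)$ & trees & local density & 2001 & \cite{Gupta}\\
$O(\log^{3}n\,(\log\log n)^{1/2})$ & all & SDP & 2001 & \cite{DV}\\
$O(\log^{3}n\,(\log\log n)^{1/4})$ & all & SDP & 2009 & \cite{Lee}\\
$O(\log n/\log\log n)$ & caterpillars & local density & 2009 & \cite{FT}\\
\hline
$O(\log^{3/2}n\,(\log\log n)^{5/2})$ & all & SDP & \multicolumn{2}{c|}{This paper}\\
\hline
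\end{tabular}
\caption{Polynomial-time approximation algorithms for bandwidth.}\label{tab:history}
\end{table}

Table~\ref{tab:history} lists the earlier algorithms. Blum, Konjevod, Ravi and
Vempala~\cite{BKRV} introduced a semidefinite programming (SDP) relaxation and rounded it by
projecting onto a random line. Feige~\cite{Feige} projected a volume-respecting embedding of
the graph metric instead. Dunagan and Vempala~\cite{DV} applied such an embedding to the SDP
solution, and Lee~\cite{Lee} improved the embedding.

\subsection{Technical Overview}

The SDP gives $n$ points in Euclidean space, with $O(r)$ points in each ball of radius
$r\ge1$. We need a function $f$ from these points to the line with a small Lipschitz constant
and a small \emph{load}, by which we mean the largest number of points sent to a unit
interval. The approximation ratio is the product of the two. This overview ignores powers of
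$\log\log n$.

\paragraph{Lipschitz approximation of Gaussian projections}
Our starting point is the lemma of this name in the paper of Kolmogorov and
Spalding-Jamieson~\cite{KS} on balanced separators. To analyze a Gaussian projection, they
replace it by a nearby function that is Lipschitz for a shortest-path metric defined by
prices. That function is built from McShane envelopes~\cite{McShane}. The additive error is
harmless because a separator involves only one distance scale.

Bandwidth involves all scales, so we make such a replacement repeatedly, each time with an
error that is negligible at the current scale. Our prices and our proof of the error bound
differ from those in~\cite{KS}.

\paragraph{Technical contribution \#1: balanced projections}
We let each value $f(x)$ perform a Brownian motion and follow the conditional expectation of
the final density of points on the line. There are $O(\log n)$ phases. In the phase of scale
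$a$ the points move by about $a$, and points within some distance $r$ move together. A phase
typically adds $a/r$ to a slope.

We correlate the motions so that the density fluctuates by only $r/a$ per phase, however
large it already is. This is done by deleting large eigenvalues (Section~\ref{sec:balance}),
in the spirit of the random walks and vector colorings of discrepancy
theory~\cite{Bansal,Nikolov,BDG}. Summing over the phases and taking a union bound multiplies
each of the two quantities by $\log n$. This alone would give the ratio $\log^2n$.

\paragraph{Technical contribution \#2: a reserve of slope}
If $f$ is already bi-Lipschitz on the balls of radius $r$, the fluctuation drops to
$\sqrt{r/a}$. Then $r=a\log n$ gives constant slope and load $\log^{3/2}n$. Where $f$ is far
from bi-Lipschitz, the same load requires a radius as small as $a\sqrt{\log n}$, and the
resulting slopes must not accumulate.

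We therefore require $f$ to increase along each path by less than the length of the path. The
difference, or reserve, is proportional to the number of points in a tube around the path.
Now take a path with no slope to spare. Then $f$ is bi-Lipschitz on a thin tube around it, so
nearby failures of the bi-Lipschitz condition involve points outside that tube. These points
release their reserve when the tube shrinks. A Lipschitz approximation moves the released
slope to where it is needed (Section~\ref{sec:reserve}).

\subsubsection{Model of computation}
As is customary for SDP rounding, we work in real arithmetic, with spectral decomposition and
Gaussian sampling as polynomial-time primitives. We have not tried to optimize the running
time.

\section{Preliminaries}

Put $\Lambda=\ln n$ and $\lambda=\ln\Lambda$. We assume throughout that $n$ exceeds a
suitable absolute constant. Balls $B(x,r)$ are closed. A metric has \textbf{linear growth} if
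$|B(x,r)|\le1+r$ for all $x$ and all $r\ge0$. We write $\gamma_s$ for the centered Gaussian
density of variance $s$.

We use the relaxation of~\cite{BKRV} in the following form:
\begin{subequations}\label{eq:sdp}
\begin{align}
\min\ \ b^2\qquad\text{subject to}\qquad \|v_x-v_y\|^2&\le b^2 && \forall xy\in E,\\
\sum_{y\in S}\|v_x-v_y\|^2&\ge |S|^3/12 && \forall x\in V,\ S\subseteq V\setminus\{x\}.
\label{eq:spread}
\end{align}
\end{subequations}

\begin{proposition}\label{prop:sdp}
In polynomial time one can find a Euclidean metric $d$ on $V$ that has linear growth and
satisfies $d(x,y)\le5\bw(G)$ for all $xy\in E$.
\end{proposition}
\begin{proof}
In an ordering, the $i$th closest vertex to $x$ is at distance at least $i/2$. So an optimal
ordering is a one-dimensional solution of~\eqref{eq:sdp} with $b=\bw(G)$.
Constraints~\eqref{eq:spread} can be separated by sorting, so we can find a solution with
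$b\le\frac54\bw(G)$. Put $d(x,y)=4\|v_x-v_y\|$. Applying~\eqref{eq:spread} to
$S=B(x,r)\setminus\{x\}$ gives $|S|\le\sqrt{12}\,r/4\le r$.
\end{proof}

Sections~\ref{sec:balance}--\ref{sec:algorithm} prove the following.

\begin{theorem}\label{thm:line}
Let $(V,d)$ be an $n$-point Euclidean metric with linear growth. A randomized polynomial-time
algorithm finds, with probability $1-O(1/n)$, a $2$-Lipschitz function $f:V\to\RR$ of load
$O(\Lambda^{3/2}\lambda^{5/2})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:line} to the metric of Proposition~\ref{prop:sdp} and sort the
vertices by $f$. The vertices between the two ends of an edge have their values in an
interval of length $10\bw(G)$. There are $O(\bw(G)\Lambda^{3/2}\lambda^{5/2})$ of them.
\end{proof}

\paragraph{Parameters}
Let $c_0>0$ be a small absolute constant, and let $C_0$ be a large one chosen after $c_0$.
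Let $K$ be a power of two with $\Lambda^4\le K<2\Lambda^4$, and let $N$ be the least integer
with $K^N\ge n$. Define
\[
 Q=C_0\Lambda^{1/2}\lambda^{5/2},\qquad a_k=K^{N+1-k},\qquad
 w_k=\max\{1,\sqrt K\,a_k\}\qquad(1\le k\le N+2).
\]
For $1\le k\le N$, \textbf{block} $k$ consists of the $O(\lambda)$ powers of two $a$ with
$a_{k+1}<a\le a_k$. We call them its \textbf{scales}. We have $Q\le\Lambda$, and for $k\le N$,
\begin{equation}\label{eq:parameters}
 Q^2a_k\le w_k,\qquad w_{k+1}\le a_k/\Lambda^2,\qquad w_{k+2}\le a_{k+1}.
\end{equation}

\section{Balanced Gaussian projections}\label{sec:balance}

For a positive semidefinite matrix $A\in\RR^{V\times V}$ write $\|e\|_A=(e^TAe)^{1/2}$. The
next lemma turns a bound in $n$ particular directions into a bound in all directions.

\begin{lemma}\label{lem:balance}
Let $A\ne0$ be positive semidefinite with nonnegative entries, and let $(\psi_x)_{x\in V}$ be
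unit vectors with nonnegative inner products. Put
\[
 \theta=\max_{x\in V}\big\|(\langle\psi_x,\psi_y\rangle)_{y\in V}\big\|_A^2 .
\]
In polynomial time one can find unit vectors $(\phi_x)_{x\in V}$ such that\\
(a) $\|\phi_x-\phi_y\|\le6\|\psi_x-\psi_y\|$ for all $x,y$, and\\
(b) $\|(\langle u,\phi_y\rangle)_{y\in V}\|_A^2\le25\theta$ for every unit vector $u$.
\end{lemma}
\begin{proof}
Let $I=\lceil\log_2n\rceil$. We define weights $p_i:V\to[0,2^{-i}]$ for $i=0,\dots,I$,
starting with $p_0\equiv1$. The matrix
\[
 W_i=\sum_{y,z}A_{yz}\,p_i(y)p_i(z)\,\psi_y\psi_z^T
\]
is positive semidefinite. By nonnegativity, $\psi_x^TW_i\psi_x\le4^{-i}\theta$ for every $x$.
For $i<I$, let $P_i$ project onto the eigenvectors of $W_i$ with eigenvalue at most
$4^{1-i}\theta$. Then $\|\psi_x-P_i\psi_x\|\le1/2$, and we set
$p_{i+1}(x)=p_i(x)\|\psi_x-P_i\psi_x\|$. Let $P_I$ be the identity and put
\[
 \phi_x=\bigoplus_{i=0}^I p_i(x)P_i\psi_x .
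\]
Summand $i<I$ has squared norm $p_i(x)^2-p_{i+1}(x)^2$, so $\|\phi_x\|=1$.

\textbf{(a)} The weight $p_i(x)$ is a product of $i$ factors in $[0,1/2]$, each
$1$-Lipschitz in $\psi_x$. Thus summand $i$ is $(2^{-i}+i2^{1-i})$-Lipschitz in $\psi_x$.
These numbers sum to at most $6$.

\textbf{(b)} Write $u=\bigoplus_iu_i$. By the triangle inequality the seminorm in (b) is at
most $\sum_i(u_i^TP_iW_iP_iu_i)^{1/2}$. Term $i<I$ is at most $2^{1-i}\sqrt\theta$. Every
entry of $A$ is at most $\max_xA_{xx}\le\theta$, so $\|W_I\|\le4^{-I}n^2\theta\le\theta$.
The sum is therefore at most $5\sqrt\theta$.
\end{proof}

\section{Lipschitz approximation with a reserve}\label{sec:reserve}

In this section $(V,d)$ is any metric with linear growth.

\subsection{Routes and tame functions}

\begin{definition}
A \textbf{route} $\Gamma$ from $x$ to $y$ is a sequence $x=x_0,\dots,x_\ell=y$ of points
($\ell\ge0$, repetitions allowed) in which some pairwise disjoint intervals of indices are
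designated as \textbf{tracks}. Each track has a \textbf{width} $w\in\{w_1,\dots,w_{N+2}\}$,
and its consecutive points are at distance at least $w$. Its \textbf{reward} is
\begin{equation}\label{eq:reward}
 -22w+\sum_i\big|B_i\setminus(B_{i-1}\cup\dots\cup B_{i-8})\big|,
\end{equation}
where $B_i=B(x_i,2w)$ for indices $i$ of the track and $B_i=\varnothing$ otherwise. Its
\textbf{tube} is $\bigcup_iB_i$. We put
\[
 \len(\Gamma)=\sum_id(x_{i-1},x_i),\qquad
 \cost(\Gamma)=\len(\Gamma)-\tfrac1{100}\cdot(\text{total reward of the tracks}).
\]
The route has \textbf{level} $k$ if all its widths are at most $w_k$. A function $F:V\to\RR$
is \textbf{$k$-tame} if $F(y)-F(x)\le\cost(\Gamma)$ for all $x,y$ and all routes $\Gamma$ of
level $k$ from $x$ to $y$.
\end{definition}

The sum in~\eqref{eq:reward} is at least the size of the tube. It looks back only eight
points so that cheapest routes can be computed.

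Since $|B_i|\le3w$, the reward of a track is at most three times its length. Hence
$\cost(\Gamma)\ge0.97\len(\Gamma)$, and the zero function is $1$-tame. The $k$-tame functions
form a convex set. They are $(k+1)$-tame and $1$-Lipschitz.

We write $\len[i,j]$ for the length of the part of a route between indices $i<j$.

\begin{lemma}\label{lem:cut}
Let $\Gamma'=(x_0,\dots,x_i)$ and $\Gamma''=(x_j,\dots,x_\ell)$ with $i<j$, and let both
inherit their tracks from $\Gamma$. Then
$\cost(\Gamma')+\cost(\Gamma'')\le\cost(\Gamma)-\frac34\len[i,j]$.
\end{lemma}
\begin{proof}
It suffices to show that the total reward drops by at most $25\len[i,j]$. The terms
of~\eqref{eq:reward} at surviving indices can only grow. A track that disappears loses at
most three times its length. A track that is shortened loses at most $3w$ per deleted point,
which is at most three times its deleted length. A track that contains both $i$ and $j$ is
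split in two, and loses a further $22w\le22\len[i,j]$.
\end{proof}

\subsection{Flat pairs and prices}\label{sec:prices}

Fix $k\le N$ and a function $F:V\to\RR$. A pair $\{z,z'\}$ is \textbf{flat} if
\[
 d(z,z')\ge100a_{k+1}\qquad\text{and}\qquad|F(z)-F(z')|\le d(z,z')/4 .
\]
For each scale $a$ of block $k$ define
\[
 r_a(x)=\min\big(\{Q^2a\}\cup\{r: B(x,r)\text{ contains at least $Qa$ disjoint flat pairs}\}\big).
\]
This function is computable by maximum matching, and it is $1$-Lipschitz. Linear growth gives
$r_a(x)\ge Qa$. Write $r_a(x,y)=\min\{r_a(x),r_a(y)\}$, and define the \textbf{prices}
\[
 \omega_a(x,y)=
 \begin{cases}
 \dfrac{c_0Qa}{\lambda^2}\,\min\Big\{1,\dfrac{d(x,y)}{r_a(x,y)}\Big\}&\text{if }r_a(x,y)<Q^2a,\\[6pt]
 0&\text{otherwise,}
 \end{cases}
 \qquad\qquad \omega=\sum_{a\text{ in block }k}\omega_a .
\]
Since $r_a\ge Qa$, we have $\omega\le d/4$. For a route put
$\omega(\Gamma)=\sum_i\omega(x_{i-1},x_i)$.

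\begin{lemma}[Lipschitz approximation]\label{lem:approx}
Suppose that $F=\frac12(F'+F'')$, where $F'$ is $k$-tame and $F''$ is $(k+2)$-tame. Given
$F$, one can compute in polynomial time a function $H:V\to\RR$ such that\\
(a) $|H(x)-F(x)|\le w_k$ for all $x$, and\\
(b) $H+h$ is $(k+2)$-tame whenever $|h(x)-h(y)|\le\omega(x,y)$ for all $x,y$.
\end{lemma}
\begin{proof}
Let $c(x,y)$ be the minimum of $\cost(\Gamma)-\omega(\Gamma)$ over the routes of level $k+2$
from $x$ to $y$. This is a shortest-path problem on polynomially many states: a state records
the current point, the width of the current track if there is one, and the last eight points
of that track. Every route has $\cost(\Gamma)-\omega(\Gamma)\ge0$, so there are no negative
cycles. Thus the minimum is attained and computable. Routes can be concatenated, so $c$
satisfies the triangle inequality. Define the envelope
\[
 H(y)=\min_{x\in V}\{F(x)+c(x,y)\}.
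\]
For every route of level $k+2$ from $x$ to $y$ we have
$H(y)-H(x)\le\cost(\Gamma)-\omega(\Gamma)$ and $h(y)-h(x)\le\omega(\Gamma)$. This proves (b).

Clearly $H\le F$. To finish (a), fix $x,y$ and a route $\Gamma=(x_0,\dots,x_\ell)$ that
attains $c(x,y)$. The function $F$ is $(k+2)$-tame, so the slack
$S=\cost(\Gamma)-(F(y)-F(x))$ is nonnegative. We must show that
\begin{equation}\label{eq:goal}
 \omega(\Gamma)\le S+w_k .
\end{equation}
Write $w'=w_{k+2}$, and consider the thin and thick neighborhoods
\[
 T=\bigcup_iB(x_i,2w')\ \subseteq\ U=\bigcup_iB(x_i,w_k).
\]

\textbf{Step 1: the route is nearly straight.}
Replace the part between indices $i<j$ by a single step outside all tracks. By
Lemma~\ref{lem:cut} and $\omega\le d/4$, this increases $\cost-\omega$ by at most
$d(x_i,x_j)-\frac12\len[i,j]$. Minimality of $\Gamma$ gives
\begin{equation}\label{eq:straight}
 \len[i,j]\le2d(x_i,x_j).
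\end{equation}

\textbf{Step 2: $|U\setminus T|\le200S+22w_k$.}
Consider a track of $\Gamma$ of width $w$. If two of its balls $B_i,B_j$ meet, then
$\len[i,j]\le8w$ by~\eqref{eq:straight}, so $|i-j|\le8$. Hence its reward is exactly the size
of its tube minus $22w$.

Suppose that a point of $B_i$ also lies in the tube of another track of width at most $w$.
By~\eqref{eq:straight} again, $x_i$ is within $8w$ of an end of its own track. So the point
is within $10w$ of one of the two ends, and there are at most $22w$ such points. Adding the
tubes in order of increasing width shows that the total reward is at most $|T|$. Therefore
\[
 \cost(\Gamma)\ge\len(\Gamma)-|T|/100 .
\]
Now mark $x_0$, and repeatedly mark the first later point at distance at least $w_k$ from the
last marked one. The marked points form a track of width $w_k$ whose tube contains $U$.
Appending one step to $y$ gives a route of level $k$ and length at most $\len(\Gamma)$. Thus
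\[
 F'(y)-F'(x)\le\len(\Gamma)-(|U|-22w_k)/100 .
\]
Together with $F''(y)-F''(x)\le\cost(\Gamma)$, these inequalities give
$S\ge(|U|-|T|-22w_k)/200$.

\textbf{Step 3: at most $12S$ points belong to flat pairs contained in $T$.}
For each such pair choose indices $i<j$ with one point of the pair within $2w'$ of $x_i$ and
the other within $2w'$ of $x_j$. Call $[i,j]$ a flat interval.
By~\eqref{eq:parameters} we have $d(x_i,x_j)\ge96w'$. Since $F$ is $1$-Lipschitz,
\[
 F(x_j)-F(x_i)\le d(x_i,x_j)/4+5w'\le\len[i,j]/3 .
\]
Select flat intervals greedily in order of decreasing length, skipping those that share a
step with one already selected. Let $L$ be the total selected length. Remove the selected
intervals one by one using Lemma~\ref{lem:cut}, and apply tameness to the remaining pieces.
This gives $F(y)-F(x)\le\cost(\Gamma)-\frac34L+\frac13L$, so $L\le3S$.

Every flat interval shares a step with a selected interval $[i,j]$ that is at least as long.
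The corresponding flat pair then lies in $B(x_i,3\len[i,j])$, which has at most $4\len[i,j]$
points. So at most $4L\le12S$ points are involved.

\textbf{Step 4: paying the prices.}
Let $X$ consist of $U\setminus T$ and the points counted in Step 3. Then $|X|\le212(S+w_k)$,
and $X$ meets every flat pair contained in $U$.

Fix a scale $a$ of the block and a power of two $r$. Consider the steps $(x_{i-1},x_i)$ for
which $r_a(x_{i-1},x_i)$ lies in $[r/2,r)$ and is less than $Q^2a$. Such a step has an end
$v$ with $r_a(v)=r_a(x_{i-1},x_i)$. The ball $B(v,r_a(v))$ contains $Qa$ disjoint flat pairs,
and it lies in $U$ by~\eqref{eq:parameters}. So at least $Qa$ points of $X$ are within $r$
of $v$.

On the other hand, fix $z\in X$. By~\eqref{eq:straight}, the part of the route between its
first and last visits to $B(z,r)$ has length at most $4r$. Hence the sum of
$\min\{1,2d(x_{i-1},x_i)/r\}$ over the steps with an end in $B(z,r)$ is at most $10$.

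By double counting, the steps under consideration have total price $\omega_a$ at most
$10c_0|X|/\lambda^2$. There are $O(\lambda^2)$ relevant pairs $(a,r)$, because
$Qa\le r_a\le Q^2a$ and $Q\le\Lambda$. Thus $\omega(\Gamma)=O(c_0|X|)$, which
proves~\eqref{eq:goal} when $c_0$ is small enough.
\end{proof}

\section{The rounding algorithm}\label{sec:algorithm}

\subsection{Vectors with a prescribed correlation radius}

The following lemma is the only place where we use that $d$ is Euclidean.

\begin{lemma}\label{lem:kernel}
Given a $1$-Lipschitz function $r:V\to(0,\infty)$, one can compute unit vectors $\psi_x$ with
\[
 0\le\langle\psi_x,\psi_y\rangle\le e^{-\lambda d(x,y)^2/r(x)^2},\qquad
 \|\psi_x-\psi_y\|\le\frac{O(\sqrt\lambda)\,d(x,y)}{\min\{r(x),r(y)\}} .
\]
\end{lemma}
\begin{proof}
The Gaussian kernel is positive semidefinite on Euclidean space. So for each integer $j$
there are unit vectors $\psi^j_x$ with
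$\langle\psi^j_x,\psi^j_y\rangle=\exp(-4\lambda d(x,y)^2/4^j)$. Put
$\alpha_j(x)=\cos(\frac\pi2(j-\log_2r(x)))$ if $|j-\log_2r(x)|<1$, and $\alpha_j(x)=0$
otherwise. Then $\sum_j\alpha_j(x)^2=1$. Let $\psi_x=\bigoplus_j\alpha_j(x)\psi^j_x$.

Only indices with $r(x)/2<2^j<2r(x)$ occur in $\psi_x$, which gives the first bound. The
second follows from $\|\psi^j_x-\psi^j_y\|\le\sqrt{8\lambda}\,d(x,y)/2^j$ and
$\|\alpha(x)-\alpha(y)\|\le\frac\pi2|\log_2(r(x)/r(y))|$.
\end{proof}

\subsection{The process}

The algorithm maintains $f=F+g$ and a remaining variance $s$. The part $F$ is kept tame. The
part $g$ collects the slowly varying increments. Put $\eps=1/64$ and $M=n^6$.

\medskip\noindent
\fbox{\parbox{0.97\textwidth}{
\textbf{Main.} Set $F=g=0$ and $s=a_1^2$. Call ${\tt Prepare}(1)$. For $k=1,\dots,N$: call
${\tt Prepare}(k+1)$ if $k<N$, and then call ${\tt Phase}(a)$ for the scales $a$ of block $k$
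in decreasing order. Return $f$.

\medskip
${\tt Prepare}(k)$. Let $F_k$ be the current $F$. From $F_k$ compute $r_a$ and $\omega_a$ for
block $k$ as in Section~\ref{sec:prices}, and the function $H_k$ of Lemma~\ref{lem:approx}.
Set $F\leftarrow(1-\eps)F+\eps H_k$.

\medskip
${\tt Phase}(a)$. Compute $\psi$ from $r_a$ by Lemma~\ref{lem:kernel}. Put
$\chi_x=r_a(x)/(Q^2a)$ and $\delta=3a^2/(4M)$. Repeat $M$ times:
\begin{enumerate}
\item Compute $\phi$ by Lemma~\ref{lem:balance} from $\psi$ and $A_{xy}=\gamma_s(f(x)-f(y))$.
\item Draw a standard Gaussian vector $u$ and put $\xi_x=\sqrt\delta\,\langle u,\phi_x\rangle$.
\item Set $g(x)\leftarrow g(x)+\chi_x\xi_x$ and $F(x)\leftarrow F(x)+(1-\chi_x)\xi_x$ for all
$x$. Set $s\leftarrow s-\delta$.
\item Abort unless $g$ is $\eps$-Lipschitz and the change $h$ of $F$ since the start of this
phase satisfies $|h(x)-h(y)|\le\frac\eps2\omega_a(x,y)$ for all $x,y$.
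\end{enumerate}}}
\medskip

During ${\tt Phase}(a)$ the variance $s$ decreases from $a^2$ to $a^2/4$. There are
$O(\Lambda)$ phases, and at the end $s=1$. Each block is prepared one block in advance, so
that the error of Lemma~\ref{lem:approx} is small compared with $\sqrt s$. We mix in only an
$\eps$ fraction of $H_k$, so that pairs which are not flat stay well separated.

\begin{lemma}\label{lem:invariant}
The following hold as long as the algorithm has not aborted.\\
(a) Each $F_k$ satisfies the hypothesis of Lemma~\ref{lem:approx}, and the final $F$ is
$1$-Lipschitz.\\
(b) During the phases of block $k$, the function $f-F_k$ is $\frac18$-Lipschitz.\\
(c) In line 1 of ${\tt Phase}(a)$, the parameter $\theta$ of Lemma~\ref{lem:balance} is
$O(Q^2a)$.
\end{lemma}
\begin{proof}
\textbf{(a)} We have $F_1=H_1=0$. We claim that at the start of iteration $k$ of the main
loop,
\[
 F=(1-\eps)J_k+\eps H_k\qquad\text{for some $(k+1)$-tame function }J_k .
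\]
This holds with $J_1=0$. Given the claim for $k<N$, the function $F_{k+1}$ is the average of
the $(k+1)$-tame function $J_k$ and the $(k+2)$-tame function $(1-2\eps)J_k+2\eps H_k$. So
Lemma~\ref{lem:approx} applies to it. Let $h_k$ be the total change of $F$ in the phases of
block $k$. After them we have $F=(1-\eps)J_{k+1}+\eps H_{k+1}$ with
\[
 J_{k+1}=(1-\eps)J_k+\eps\Big(H_k+\frac{h_k}{\eps(1-\eps)}\Big).
\]
This function is $(k+2)$-tame by line 4 and Lemma~\ref{lem:approx}(b), which proves the
claim. In the same way, the final function $(1-\eps)J_N+\eps(H_N+h_N/\eps)$ is $(N+2)$-tame.

\textbf{(b)} The difference $f-F_k$ is the sum of $g$, the changes made by at most two calls
to ${\tt Prepare}$, the function $h_{k-1}$ (if $k>1$), and the current part of $h_k$. Their
Lipschitz constants sum to at most $\eps+2\cdot2\eps+2\cdot\eps/8<1/8$.

\textbf{(c)} Fix $x$, and write $r=r_a(x)$ and $e_y=\langle\psi_x,\psi_y\rangle\in[0,1]$.
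The set $\{y:d(x,y)<r\}$ contains fewer than $Qa$ disjoint pairs that are flat for $F_k$.
Deleting a maximal family of such pairs leaves a set $Y$ with no flat pair. By (b),
\[
 d(y,z)\le100a+8|f(y)-f(z)|\qquad(y,z\in Y).
\]
By linear growth, for $y\in Y$ and $i\ge1$ only $O(ia)$ points $z\in Y$ satisfy
$|f(y)-f(z)|\le ia$. Hence $\sum_{z\in Y}A_{yz}=O(1)$, and
$\|e\mathbf 1_Y\|_A^2=O(|Y|)=O(Q^2a)$. For the other points, Lemma~\ref{lem:kernel} gives
\[
 \sum_{y\notin Y}e_y\le2Qa+\sum_{i\ge1}(1+(i+1)r)\Lambda^{-i^2}=O(Qa).
\]
All entries of $A$ are $O(1/a)$, so $\|e\mathbf 1_{V\setminus Y}\|_A^2=O(Q^2a)$ as well.
\end{proof}

\subsection{Wrap-up: proof of Theorem~\ref{thm:line}}

We regard all increments after an abort as zero. We use the standard maximal inequality for
martingales with conditionally Gaussian increments. If the conditional variances always sum
to at most $v$, then with probability at least $1-2n^{-8}$ the martingale never moves more
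than $4\sqrt{v\Lambda}$ from its start.

\begin{lemma}\label{lem:abort}
The algorithm aborts with probability $O(1/n)$.
\end{lemma}
\begin{proof}
Consider a phase of scale $a$ and points with $r_a(x)\le r_a(y)$. By
Lemmas~\ref{lem:balance}(a) and~\ref{lem:kernel},
\begin{align*}
 \|\chi_x\phi_x-\chi_y\phi_y\|&\le\chi_x\|\phi_x-\phi_y\|+|\chi_x-\chi_y|
   =O(\sqrt\lambda)\,\frac{d(x,y)}{Q^2a},\\
 \|(1-\chi_x)\phi_x-(1-\chi_y)\phi_y\|&\le\|\phi_x-\phi_y\|+|\chi_x-\chi_y|
   =O(\sqrt\lambda)\min\Big\{1,\frac{d(x,y)}{r_a(x,y)}\Big\}.
\end{align*}
By the first bound, $g(x)-g(y)$ has total variance $O(\Lambda\lambda\,d(x,y)^2/Q^4)$ over all
phases. The maximal inequality bounds it by
$O(\Lambda\sqrt\lambda/Q^2)\,d(x,y)\le\eps\,d(x,y)$.

If $r_a(x,y)=Q^2a$, then $\chi_x=\chi_y=1$, so $h(x)=h(y)=0$ in line 4. Otherwise the second
bound and the maximal inequality give
$|h(x)-h(y)|\le O(a\sqrt{\Lambda\lambda})\min\{1,d(x,y)/r_a(x,y)\}$. This is at most
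$\frac\eps2\omega_a(x,y)$ when $C_0$ is large enough. A union bound over pairs and phases
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
The algorithm runs in polynomial time. If it does not abort, $f$ is $(1+\eps)$-Lipschitz by
Lemma~\ref{lem:invariant}(a). It remains to bound the load. For a fixed $t\in\RR$ we follow
\[
 \rho(t)=\sum_{x\in V}\gamma_s(t-f(x)),
\]
which starts at a value at most $n/a_1\le1$.

The call ${\tt Prepare}(1)$ leaves $f$ unchanged. The call ${\tt Prepare}(k+1)$ is made when
$s=a_k^2$, and by~\eqref{eq:parameters} it moves each value by some $b$ with
$|b|\le a_k/\Lambda^2$. If $|z|\le\Lambda a_k/2$, then
$\gamma_s(z-b)\le(1+1/\Lambda)\gamma_s(z)$. Otherwise
$\gamma_s(z-b)\le e^{-\Lambda^2/32}\le1/n$. So the call raises $\rho(t)$ to at most
$(1+1/\Lambda)\rho(t)+1$.

Now consider one repetition in ${\tt Phase}(a)$, and put $z_x=t-f(x)$. Since $\|\phi_x\|=1$,
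each $\xi_x$ has variance exactly $\delta$. Hence the increment
$\sum_x(\gamma_{s-\delta}(z_x-\xi_x)-\gamma_s(z_x))$ has conditional mean zero. Write it as
\[
 -\sum_x\gamma_s'(z_x)\xi_x+R .
\]
The remainder $R$ also has conditional mean zero. Taylor's theorem gives
$|R|\le O(a^{-3})\sum_x(\delta+\xi_x^2)$, so $\EE R^2=O(n^2/M^2)$.

The linear term is Gaussian with variance $\delta\|\sum_x\gamma'_s(z_x)\phi_x\|^2$. To bound
it, take a unit vector $v$, and put $e_x=\langle v,\phi_x\rangle$ and
$q=\sum_xe_x\gamma_{s/2}(\cdot-f(x))$. Then $\|q\|_{L^2}^2=\|e\|_A^2=O(Q^2a)$ by
Lemmas~\ref{lem:balance}(b) and~\ref{lem:invariant}(c). By Cauchy--Schwarz,
\[
 \Big(\sum_x\gamma_s'(z_x)e_x\Big)^2=(\gamma'_{s/2}*q)(t)^2
 \le\|\gamma_{s/2}'\|_{L^2}^2\,\|q\|_{L^2}^2=O(a^{-3})\cdot O(Q^2a).
\]
So the linear term has variance $O(Q^2/M)$.

There are $N\le\Lambda$ calls to ${\tt Prepare}$. Thus the final $\rho(t)$ is at most
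$O(\Lambda)$ plus a weighted sum of the $O(M\Lambda)$ increments, with deterministic weights
in $[1,3]$. The linear terms contribute $O(Q\Lambda)$ except with probability $2n^{-8}$. By
Chebyshev's inequality, the remainders contribute at most $1$ except with probability
$O(n^2\Lambda/M)$. So with probability $1-O(1/n)$ we end with $\rho(t)=O(Q\Lambda)$ for all
integers $|t|\le n^2$.

Finally, the maximal inequality gives $|f(x)|\le4a_1\sqrt\Lambda+\sum_kw_k<n^2$ for all $x$
with probability $1-O(1/n)$. At the end $s=1$, so $[t,t+1]$ contains at most
$\rho(t)/\gamma_1(1)$ values. The load is $O(Q\Lambda)=O(\Lambda^{3/2}\lambda^{5/2})$.
\end{proof}

\section{Bandwidth versus local density}

This section proves Theorem~\ref{thm:density}. It is independent of
Sections~\ref{sec:balance}--\ref{sec:algorithm}.

\subsection{Lower bound: a comb of expanders}

We combine the two known sources of a gap, expanders and combs with teeth of many
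lengths~\cite{CS}, so that their effects multiply.

Fix a cubic graph on $m$ nodes with edge expansion at least a constant $c>0$, where $m$ is
large. Put
\[
 p=\lceil\log_2m\rceil,\qquad h=\lfloor p/\log_2p\rfloor,\qquad
 \ell_i=p^{4i},\qquad s_i=p^2\ell_i .
\]
An \emph{$i$-tooth} is a copy of the expander with each edge replaced by a path of length
$\ell_i$. It has between $m\ell_i$ and $2m\ell_i$ vertices and diameter $O(p\ell_i)$. To build
$G$, start with a path on $m\ell_{h+1}$ vertices, the \emph{spine}. For each $i=1,\dots,h$,
join every $s_i$th vertex of the spine by one edge to a new $i$-tooth. The graph has
$m^{O(1)}$ vertices.

\begin{lemma}\label{lem:comb}
$D(G)=O(m/p)$ and $\bw(G)=\Omega(mh)$.
\end{lemma}
\begin{proof}
A ball of radius $r$ contains at most $2r+1$ spine vertices and meets at most $2r/s_i+2$ of
the $i$-teeth. The indices $i$ with $p\ell_i<2r$ contribute at most
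$\sum_i(2r/s_i+2)\cdot2m\ell_i=O(rm/p)$ vertices. For every other $i$, the ball meets at most
three $i$-teeth, and in each of them $O(2^{r/\ell_i})=O(\sqrt m)$ paths. These indices
contribute $O(rh\sqrt m)$ vertices. Hence $D(G)=O(m/p)$.

Next, split an $i$-tooth into two sides, each with at least a third of its vertices, and let
$q$ be the number of edges cut. One side contains $j\le m/2$ nodes of the expander, and
$q\ge cj$. Each path that meets this side either ends at one of these $j$ nodes or is cut. So
$m\ell_i/3\le(4j+q)\ell_i$, and $q=\Omega(m)$.

Consider an ordering of bandwidth $b$. We may assume $b\le mp$, since $h\le p$. The
\emph{window} of a tooth is the interval of positions spanned by the middle third of its
vertices. For an $i$-tooth it has length at least $m\ell_i/4$. Every gap between consecutive
positions of the window is crossed by $\Omega(m)$ edges of the tooth.

Let $W$ be an interval of length at least $m\ell_{i+1}/4\ge7bs_i$ inside the span of the
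spine. Some spine vertex lies within $b$ positions of the midpoint of $W$, and an entire
$i$-tooth lies within graph distance $2s_i$ of that vertex. So $W$ contains this tooth and
its window. Starting from the span of the spine, we obtain nested windows of an $h$-tooth, an
$(h-1)$-tooth, and so on. A gap in the innermost window is crossed by $\Omega(mh)$ edges of
disjoint teeth. The teeth have maximum degree three, so these edges have $\Omega(mh)$
distinct left ends. All of them lie within $b$ positions of the gap.
\end{proof}

Taking $m=n^{\Theta(1)}$ and adding isolated vertices proves the lower bound in
Theorem~\ref{thm:density}.

\subsection{Upper bound: local random functions}

Components can be ordered separately, so let $G$ be connected with at most $n$ vertices. Let
$d$ be the graph metric multiplied by $2D(G)$. It has linear growth. It suffices to find
$f:V\to\RR$ whose Lipschitz constant and load are both $\Lambda\lambda^{O(1)}$. We again add
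one scale at a time, now with bounded increments.

We need a padded partition that depends only on local randomness. It uses exponential
clocks~\cite{BNS}. As in~\cite{KLMN}, its padding is governed by the local growth.

\begin{lemma}\label{lem:partition}
Take any metric on at most $n$ points and any $a>0$. Let $\nu(z)=\exp(-e^{z/a})$ for
$z\le2a\lambda$, and $\nu(z)=0$ otherwise. Draw independent standard exponentials $E_y$, and
assign each $x$ to the center $y$ that minimizes $E_y/\nu(d(x,y))$. Put
\[
 \beta_a(x)=1+\ln\frac{|B(x,3a\lambda)|}{|B(x,a)|},\qquad t_a(x)=\frac a{240\beta_a(x)} .
\]
With probability at least $1/2$, all points of $B(x,t_a(x))$ get the same center.
\end{lemma}
\begin{proof}
Write $\beta=\beta_a(x)$, $t=t_a(x)$ and $\nu^\pm_y=\nu(d(x,y)\mp t)$. The center $y$ takes
the whole ball with probability at least $\nu_y^-/Z$, where
$Z=\sum_z\nu_z^+\ge e^{-e}|B(x,a)|$. The points $y$ with $e^{d(x,y)/a}>20\beta$ contribute at
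most $|B(x,3a\lambda)|e^{-7\beta}\le Z/4$ to $Z$. Every other point has
$d(x,y)+t\le2a\lambda$, because $\beta\le1+\Lambda$, and so
$\nu_y^-/\nu_y^+\ge1-60\beta t/a=3/4$. Thus $\sum_y\nu_y^-\ge9Z/16$.
\end{proof}

Let $a$ range over the powers of two in $[2,2n)$. Put
$\bar t_a(x)=\min_z\{t_a(z)+d(x,z)\}$. This function is $1$-Lipschitz and at most $t_a(x)$.
The minimizer lies within $a/2$ of $x$, so $\bar t_a(x)\ge a/(240\beta^*_a(x))$, where
\[
 \beta_a^*(x)=1+\ln\big(|B(x,4a\lambda)|/|B(x,a/2)|\big).
\]
Draw a partition $P$ from Lemma~\ref{lem:partition}, give each center an independent uniform
label in $[0,1]$, and put
\[
 u(x)=(\text{label of the center of }x)\cdot\min\{1,\ d(x,V\setminus P(x))/\bar t_a(x)\}.
\]
Add $\lceil\log_2\Lambda\rceil$ independent copies of $u$, and let $Y_a(x)\in[0,1]$ be twice
the distance from this sum to the nearest integer. Then:
\begin{enumerate}
\item[(Y1)] $Y_a(x)$ depends only on the clocks and labels of the points in $B(x,3a\lambda)$.
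\item[(Y2)] The law of $Y_a(x)$ is within total variation $1/\Lambda$ of uniform. Indeed,
conditioned on the partitions, it is uniform once the minimum equals $1$ in some copy.
\item[(Y3)] In every outcome,
$a|Y_a(x)-Y_a(y)|\le O(\lambda)(\beta^*_a(x)+\beta_a^*(y))\,d(x,y)$. Indeed,
$|u(x)-u(y)|\le2d(x,y)/\min\{\bar t_a(x),\bar t_a(y)\}$ whether or not $P(x)=P(y)$.
\end{enumerate}

Next we choose an outcome that behaves like the expectation. We use the following form of the
Beck--Fiala theorem~\cite{BF}.

\begin{lemma}\label{lem:BF}
If $v_1,\dots,v_p$ are finite-dimensional random vectors with $\|v_j\|_1\le\tau$, one can
choose an outcome of each so that $\|\sum_j(v_j-\EE v_j)\|_\infty\le2\tau$.
\end{lemma}
\begin{proof}
Write each $\EE v_j$ as a convex combination of finitely many outcomes. Suppose that $q>0$
coefficients are fractional. Keep the sum of the coefficients of each $v_j$ fixed, which
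imposes at most $q/2$ constraints on them. Also keep fixed each coordinate of the total whose
absolute entries on the fractional outcomes sum to more than $2\tau$. There are fewer than
$q/2$ such coordinates. So we can move the fractional coefficients until one becomes
integral, and repeat. A coordinate changes by at most $2\tau$ after it is released.
\end{proof}

\begin{lemma}\label{lem:outcome}
Let $f:V\to\RR$ send $O(a\Lambda^{3/2})$ points to each interval of length $a$. Let
$\mathcal I$ be the family of half-open dyadic intervals with lengths in $[a/(2\Lambda),a]$,
and put $N_I=|\{x:f(x)+aY_a(x)\in I\}|$. Some outcome of $Y_a$ has
$|N_I-\EE N_I|\le a\lambda^{O(1)}$ for all $I\in\mathcal I$.
\end{lemma}
\begin{proof}
Put $R=3a\lambda$. Call $y$ \emph{light} if $|B(y,R)|\le a/\Lambda^3$, and \emph{heavy}
otherwise.

First fix the clocks and labels of the light points. The conditional expectation of $N_I$
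given these is a sum of $q=O(a\Lambda^{3/2})$ terms in $[0,1]$. Each light point affects at
most $k=a/\Lambda^3$ terms. By Finner's generalized H\"older inequality~\cite{Finner} and
Hoeffding's lemma, such a sum deviates from its mean by more than $a$ with probability at
most $2e^{-2a^2/(kq)}=e^{-\Omega(\Lambda^{3/2})}$. Only $O(n\Lambda)$ intervals can receive a
point, so some choice has all deviations at most $a$.

Now take a maximal set of heavy points with pairwise distances greater than $2R$, and call it
the net. By linear growth, a ball of radius $iR$ with $i\ge1$ contains $O(i\Lambda^4)$ net
points. Apply Lemma~\ref{lem:partition} to the net, with a large constant multiple of
$R\lambda$ in place of $a$. Then $\beta=O(\lambda)$, the padding radius is at least $6R$, and
the parts have diameter $O(R\lambda^2)$. The padding event of a net point shares variables
with only $\Lambda^{O(1)}$ others. By the Lov\'asz local lemma, used as in~\cite{GKL}, there
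are $O(\lambda)$ partitions such that every net point is padded in one of them.

Color each net point by one such partition. Group net points that have the same color and lie
in the same part of that partition, and add each heavy point to the group of a nearest net
point. Distinct groups of one color are more than $2R$ apart. By (Y1) they affect disjoint
sets of points, each of size $O(R\lambda^2)$.

Fix the remaining variables one color at a time. Given the earlier choices and the variables
of the current color, the expectation of $(N_I)_{I\in\mathcal I}$ is a constant plus one
vector for each group. A real number lies in $O(\lambda)$ intervals of $\mathcal I$, so each
vector has $\ell_1$ norm $O(R\lambda^3)$. By Lemma~\ref{lem:BF}, each of the $O(\lambda)$
colors adds an error of $O(R\lambda^3)$.
\end{proof}

\subsection{Wrap-up: proof of the upper bound}

We take $f=\sum_aaY_a$. The sum $\sum_a\beta_a^*(x)$ telescopes to $O(\Lambda\lambda)$, so by
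(Y3) every outcome is $O(\Lambda\lambda^2)$-Lipschitz. We choose the outcomes in decreasing
order of $a$ so as to bound the load.

Let $\kappa_a$ be the density of $a\sum_{i\ge0}2^{-i}U_i$, where the $U_i$ are independent
and uniform in $[0,1]$. It is supported on $[0,2a]$, is $O(a^{-2})$-Lipschitz, and is at
least $1/(2a)$ on $[a/2,3a/2]$. It is the convolution of $\kappa_{a/2}$ with the uniform law
on $[0,a]$. Put
\[
 f_a=\sum_{a'>a}a'Y_{a'},\qquad\rho_a=\sup_t\sum_x\kappa_a(t-f_a(x)).
\]
Then $f_a$ sends at most $2a\rho_a$ points to any interval of length $a$. At the largest
scale $\rho_a\le1$.

Suppose that $\rho_a\le\Lambda^{3/2}$, and choose $Y_a$ by applying Lemma~\ref{lem:outcome}
to $f_a$. Fix $t$ and consider $\sum_x\kappa_{a/2}(t-f_a(x)-aY_a(x))$. Only $O(a\rho_a)$
points can contribute to it. By (Y2), its expectation over a random $Y_a$ is at most
$(1+O(1/\Lambda))\rho_a$.

Replace $\kappa_{a/2}(t-\cdot)$ by a step function on the finest grid of $\mathcal I$. This
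changes the sum by $O(\rho_a/\Lambda)$ in every outcome. The step function is a combination
of indicators of grid intervals of length $O(a)$, with coefficients of total absolute value
$O(1/a)$. Each such interval is a disjoint union of $O(\lambda)$ members of $\mathcal I$.
Lemma~\ref{lem:outcome} therefore gives
\[
 \rho_{a/2}\le(1+O(1/\Lambda))\rho_a+\lambda^{O(1)} .
\]
There are $O(\Lambda)$ scales, so by induction
$\rho_a\le\Lambda\lambda^{O(1)}\le\Lambda^{3/2}$ throughout. Thus $f=f_1$ has load
$\Lambda\lambda^{O(1)}$. Edges have length $2D(G)\ge1$, so sorting by $f$ gives bandwidth at
most $D(G)\Lambda^2\lambda^{O(1)}$. This completes the proof of
Theorem~\ref{thm:density}.\qed

\begin{thebibliography}{99}\small

\bibitem{Anand} A.~Anand. Greedy region growing: Improved approximations for cutwidth,
pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.

\bibitem{Bansal} N.~Bansal. Constructive algorithms for discrepancy minimization.
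In \emph{FOCS}, 2010.

\bibitem{BDG} N.~Bansal, D.~Dadush, and S.~Garg. An algorithm for Koml\'os conjecture
matching Banaszczyk's bound. \emph{SIAM J. Comput.}, 48, 2019.

\bibitem{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems.
\emph{Discrete Appl. Math.}, 3, 1981.

\bibitem{BKRV} A.~Blum, G.~Konjevod, R.~Ravi, and S.~Vempala. Semi-definite relaxations for
minimum bandwidth and other vertex-ordering problems. \emph{Theoret. Comput. Sci.}, 235, 2000.

\bibitem{BNS} N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential
clocks and the multiway cut problem. In \emph{STOC}, 2013.

\bibitem{CHKR} M.~Charikar, M.~Hajiaghayi, H.~Karloff, and S.~Rao. $\ell_2^2$ spreading
metrics for vertex ordering problems. \emph{Algorithmica}, 56, 2010.

\bibitem{CS} F.~R.~K. Chung and P.~D. Seymour. Graphs with small bandwidth and cutwidth.
\emph{Discrete Math.}, 75, 1989.

\bibitem{Chv} J.~Chv\'atalov\'a. \emph{On the bandwidth problem for graphs}. PhD thesis,
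University of Waterloo, 1980.

\bibitem{DFU} C.~Dubey, U.~Feige, and W.~Unger. Hardness results for approximating the
bandwidth. \emph{J. Comput. System Sci.}, 77, 2011.

\bibitem{DV} J.~Dunagan and S.~Vempala. On Euclidean embeddings and bandwidth minimization.
In \emph{APPROX-RANDOM}, 2001.

\bibitem{Feige} U.~Feige. Approximating the bandwidth via volume respecting embeddings.
\emph{J. Comput. System Sci.}, 60, 2000.

\bibitem{FL} U.~Feige and J.~R. Lee. An improved approximation ratio for the minimum linear
arrangement problem. \emph{Inform. Process. Lett.}, 101, 2007.

\bibitem{FT} U.~Feige and K.~Talwar. Approximating the bandwidth of caterpillars.
\emph{Algorithmica}, 55, 2009.

\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability
inequalities. \emph{Ann. Probab.}, 20, 1992.

\bibitem{Gupta} A.~Gupta. Improved bandwidth approximation for trees and chordal graphs.
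\emph{J. Algorithms}, 40, 2001.

\bibitem{GKL} A.~Gupta, R.~Krauthgamer, and J.~R. Lee. Bounded geometries, fractals, and
low-distortion embeddings. In \emph{FOCS}, 2003.

\bibitem{KS} V.~Kolmogorov and J.~Spalding-Jamieson. Fast approximation algorithms for
balanced edge and vertex separators. arXiv:2603.15782, 2026.

\bibitem{KLMN} R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor. Measured descent: A new
embedding method for finite metrics. \emph{Geom. Funct. Anal.}, 15, 2005.

\bibitem{Lee} J.~R. Lee. Volume distortion for subsets of Euclidean spaces.
\emph{Discrete Comput. Geom.}, 41, 2009.

\bibitem{McShane} E.~J. McShane. Extension of range of functions.
\emph{Bull. Amer. Math. Soc.}, 40, 1934.

\bibitem{Nikolov} A.~Nikolov. The Koml\'os conjecture holds for vector colorings.
arXiv:1301.4039, 2013.

\bibitem{Pap} C.~H. Papadimitriou. The NP-completeness of the bandwidth minimization problem.
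\emph{Computing}, 16, 1976.

\end{thebibliography}
\end{document}
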